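\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorema}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\id}{\operatorname{id}}

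\begin{document}

\title[Hidden symmetries of cotangent bundles]{Hidden symmetries of
cotangent bundles, cyclic kernels and the fundamental class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Abstract}

To cut a cotangent bundle one needs a circle action by canonical
transformations, and such an action need not come from the base. We
show that these hidden symmetries nevertheless obey the theorems of
Borel, Conner--Raymond and Gromov--Yano. We also show that, for any
closed oriented manifold $X$, the fixed set of a non-trivial
symplectic circle action on $T^*X$ cannot carry the fundamental class
of $X$.

\section*{Introduction}

Let $X$ be a closed manifold and $T^*_0X$ its cotangent bundle with
the zero section deleted. In \cite{GL} Guillemin and Lerman start from
an action of $S^1$ on $T^*_0X$ by canonical transformations. They
quantize it by Fourier integral operators, and use the projector onto
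the non-negative weight spaces to quantize the symplectic cut. The
action need not preserve the fibration over $X$. Their cones over lens
spaces, for instance, are cut out of $T^*_0S^2$ with the help of the
geodesic flow. The question we take up here is: \emph{which manifolds
have such hidden symmetries?}

For actions on $X$ itself there are classical obstructions. A circle
action forces the simplicial volume to vanish (Gromov \cite{Gr}, Yano
\cite{Ya}). In fact it kills the fundamental class in the rational
homology of $\pi_1(X)$ modulo the class of an orbit (Browder--Hsiang
\cite{BH}). If $X$ is aspherical, a compact connected group acting
effectively is a torus whose fundamental group injects into the center
of $\pi_1(X)$ (Conner--Raymond \cite{CR}). If moreover this center is
trivial, every compact Lie group acting effectively embeds in
$\Out\pi_1(X)$ (Borel \cite{Bo}).

All of this fails for smooth actions on the cotangent bundle. If $X$
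is a compact quotient of the complex ball, the circle acts on $T^*X$
by complex multiplication in the fibers. This action commutes with
dilations, is free on $T^*_0X$, and has the whole zero section as its
fixed set. Our results say, in brief:
\begin{quote}
\emph{The obstructions above hold for actions on $T^*_0X$ by canonical
transformations. Those which concern connected groups also hold for
arbitrary symplectic actions on $T^*X$.}
\end{quote}
(For Borel's theorem we need $\dim X\ge4$.) Thus the cotangent bundle
of a hyperbolic manifold cannot be cut at all, and in every dimension
$n\ge4$ there are manifolds for which $T^*_0X$ has no canonical
transformation of finite order other than the identity.

The closest earlier work known to us concerns completely integrable
actions. Answering a question of Toth and Zelditch \cite{TZ}, Lerman
and Shirokova \cite{LS} proved that an effective canonical action of
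$\bbT^n$ on $T^*_0\bbT^n$ is free, and Lerman \cite{Le} proved that it
is standard. Their proofs use the classification of contact toric
manifolds, and so require the torus to have the largest possible
dimension. We will see that the freeness holds for every compact
connected Lie group. For \emph{closed} symplectic manifolds,
Polterovich \cite{Po} and Atallah--Shelukhin \cite{AS} have given
conditions which exclude Hamiltonian diffeomorphisms of finite order.
A cotangent bundle often has such diffeomorphisms, and the problem is
to relate them to the topology of the base.

Our method is to quantize by sheaves, following Guillermou, Kashiwara
and Schapira \cite{GKS}. If $g^p=\id$, the kernel which quantizes $g$
is a $p$-th root of the identity kernel, and the trace of its $p$-th
power has a cyclic symmetry to which Smith theory applies. This use of
cyclic symmetry is due, in Floer theory, to Seidel \cite{Se} and
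Shelukhin--Zhao \cite{SZ}. Cyclic powers of sheaf kernels were used by
Chiu \cite{Ch}, following an idea of Tamarkin, and by Zhang \cite{Zh};
for Smith theory with sheaf coefficients see \cite{Tr}. What we add is
that the fundamental class of $X$ produces a morphism from the kernel
of $g$ to the identity kernel, and that this morphism must split.

The paper is organized as follows. In \S\ref{sec:1} we state the
theorems. In \S\ref{sec:2} we give the basic argument, and in
\S\ref{sec:3} we apply it to canonical circle actions. In
\S\ref{sec:4} we remove the assumption of homogeneity. Borel's theorem
concerns transformations which need not be isotopic to the identity,
and for these \cite{GKS} gives no kernel; we construct one in
\S\S\ref{sec:5}--\ref{sec:6}. The applications are in \S\ref{sec:7}.

\section{Hidden symmetries}\label{sec:1}

Throughout, $X$ is a closed connected manifold of dimension $n\ge2$,
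and until \S\ref{sec:7} it is oriented. A \emph{canonical
transformation} is a diffeomorphism of $T^*_0X$ which preserves the
one-form $\sum\xi_i\,dx_i$. Equivalently, it is a contactomorphism of
the cosphere bundle $S^*X$ preserving the coorientation. A circle
action on $T^*_0X$ or on $T^*X$ determines a cyclic subgroup
$A\subset\pi_1(X)$, generated by the projection of an orbit. This
subgroup is central.

\begin{theorema}\label{th:1}
Suppose that $S^1$ acts non-trivially on $T^*_0X$ by canonical
transformations. Then the image of $[X]$ in $H_n(\pi_1(X)/A;\QQ)$ is
zero. In particular the simplicial volume of $X$ is zero.
\end{theorema}

When the action is defined on all of $T^*X$ there is a statement which
does not involve the fundamental group. We call a diffeomorphism of
$T^*X$ \emph{Hamiltonian} if it is the time-one map of a Hamiltonian
isotopy. No condition is imposed at infinity.

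\begin{theorema}\label{th:2}
Let $g$ be a Hamiltonian diffeomorphism of $T^*X$ of prime order $p$.
Then the map
\[
H_n(\Fix g;\FF_p)\to H_n(T^*X;\FF_p)
\]
is zero. The fixed set of a non-trivial symplectic circle action on
$T^*X$ has the same property with rational coefficients, and the
conclusions of Theorem~\ref{th:1} hold for such an action.
\end{theorema}

The third theorem is about a single canonical transformation, with no
assumption on its isotopy class.

\begin{theorema}\label{th:3}
Let $n\ge4$ and let $p$ be a prime. Suppose that $\pi_1(X)$ has no
element of order $p$ and that the image of $[X]$ in
$H_n(\pi_1(X);\FF_p)$ is non-zero. Let $N$ be the universal cover of
$X$, and $\gamma$ a canonical transformation of $T^*_0N$ which
commutes with $\pi_1(X)$. If $\gamma^p=\id$ then $\gamma=\id$.
\end{theorema}

The proofs are modeled on the case of a diffeomorphism $g$ of $X$. Its
kernel $K$ is the constant sheaf on its graph, and the restriction of
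$K$ to the diagonal $\Delta$ is the constant sheaf on $\Fix g$. If the
top cohomology class of $X$ is non-zero on $\Fix g$, then Poincar\'e
duality gives a non-zero morphism from $K$ to the constant sheaf on
$\Delta$, and so $g=\id$. A canonical transformation has no fixed set
in $X$. But if it has a kernel $K$ we can still form $K|_\Delta$, and
this sheaf will play the part of the fixed set.

\section{Cyclic powers of a kernel}\label{sec:2}

We fix a prime $p$ and write $k=\FF_p$ and $C=\ZZ/p$. By a sheaf we
mean an object of the unbounded derived $\infty$-category of sheaves
of $k$-vector spaces, and all functors, including $\Hom$ and $\Gamma$,
are derived. We use the microlocal theory of \cite{KS}; see \cite{RS}
for its extension to unbounded complexes. The microsupport of $F$ is
$\ms(F)$, and $\ms^\infty(F)$ is the corresponding subset of the
cosphere bundle.

Let $u$ be a generator of $H^2(BC;k)$. We call an equivariant
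cohomology class \emph{torsion} if it is killed by a power of $u$. No
non-zero element of $H^*(BC;k)$ is torsion. We need three standard
facts.

\begin{lemma}\label{lem:2.1}
\begin{enumerate}
\item If $V$ is a complex of $k[C]$-modules with $H^i(V)=0$ for $i>n$,
then a morphism $V\to k[-n]$ in the derived category of $k[C]$ is the
same thing as an invariant linear functional on $H^n(V)$.
\item Let $\cK$ be an equivariant sheaf on a $C$-manifold $Y$. A class
in $H^*_{c,C}(Y;\cK)$ whose restriction to the fixed set is torsion is
itself torsion.
\item For a sheaf $L$ on $X$ there is a Steenrod power
$P:H^i(X;L)\to H^{ip}_C(X;L^{\otimes p})$, with $P(0)=0$ and
$P(ab)=\pm P(a)P(b)$. If $c$ generates $H^n(X;k)$ then $P(c)=ec$,
where $e\in H^{n(p-1)}(BC;k)$ divides a power of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by truncation. For (2), the quotient of the free part
of $Y$ has finite dimension, so a power of $u$ acts as zero on the
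compactly supported cohomology of any equivariant sheaf there. In (3),
$P$ sends a morphism $k_X[-i]\to L$ to its $p$-th tensor power. The
class $P(c)$ is $ec$ plus a combination of Steenrod operations of
positive degree applied to $c$ \cite[Chapter VII]{St}, and these
vanish because $\dim X=n$.
\end{proof}

Now let $N\to X$ be a connected regular covering with infinite deck
group $\Pi$, and give $N$ a metric lifted from $X$. A \emph{kernel} is
a compactly supported sheaf on $M=(N\times N)/\Pi$. Kernels are
composed by tensoring and integrating over the middle variable. The
unit is $k_\Delta$, where $\Delta\cong X$ is the diagonal. Let
$q:M\to X$ be the first projection, so that $K\circ k_X=q_*K$.

Let $\gamma$ be a canonical transformation of $T^*_0N$ which commutes
with $\Pi$. We say that $K$ \emph{quantizes} $\gamma$ if
$q_*K\cong k_X$ and if, off the zero section,
\[
\ms(K)\subset\{(x,-\xi;\gamma(x,\xi))\}.
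\]
The isomorphism $k_X\to q_*K$ is given by a section $s\in H^0(M;K)$.
The \emph{width} of $K$ is the maximum of $d(x,y)$ on its support.

\begin{lemma}\label{lem:2.2}
If $K$ quantizes $\gamma$ and $\gamma^p=\id$, then
$K^{\circ p}\cong k_\Delta$, and the section $s^{\circ p}$ of this
sheaf is non-zero.
\end{lemma}

\begin{proof}
By the estimate for the microsupport of a composition
\cite[\S1.6]{GKS}, $K^{\circ p}$ is locally constant on
$M\smallsetminus\Delta$. This set is connected, $M$ is not compact,
and $K^{\circ p}$ has compact support. So $K^{\circ p}$ is supported
on $\Delta$, where it can be identified with $q_*K^{\circ p}$. Finally
$s^{\circ p}$ induces an isomorphism $k_X\to q_*K^{\circ p}$, because
$s$ induces an isomorphism $k_X\to K\circ k_X$.
\end{proof}

The next lemma is the heart of the matter. Let $c$ be a generator of
$H^n(X;k)$, let $L=K|_\Delta$, and denote again by $s$ the restriction
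of $s$ to $\Delta$.

\begin{lemma}\label{lem:2.3}
Suppose that $K$ quantizes $\gamma$, that $\gamma^p=\id$, and that
$cs\ne0$ in $H^n(X;L)$. Then $\gamma=\id$.
\end{lemma}

\begin{proof}
By Verdier duality the dual of $H^n(X;L)$ is the space of morphisms
$L\to k_X$. Hence there is such a morphism which sends $s$ to $1$. By
adjunction it is a morphism $\eta:K\to k_\Delta$ with $\eta(s)=1$. The
morphism $\eta^{\circ p}:K^{\circ p}\to k_\Delta$ sends $s^{\circ p}$
to $1$, so by Lemma~\ref{lem:2.2} it is an isomorphism. But it factors
as
\[
K^{\circ p}\longrightarrow K\overset{\eta}{\longrightarrow}k_\Delta .
\]
Thus $k_\Delta$ is a direct summand of $K$. Comparing microsupports,
the graph of $\gamma$ contains the graph of the identity.
\end{proof}

To verify the hypothesis on $cs$ we use Rips complexes. Fix $o\in N$.
For $r\le\infty$ let $R_r$ be the simplicial complex whose simplices
are the finite subsets of $\Pi o$ of diameter at most $r$. We regard
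its points as probability measures. Fix $D>\operatorname{diam}X$. An
invariant partition of unity gives an equivariant map $f:N\to R_{2D}$
with $f(x)$ supported within distance $D$ of $x$. It induces maps
$f:X\to R_r/\Pi$ for $r\ge2D$.

\begin{proposition}\label{prop:2.4}
Let $K$ quantize $\gamma$, with $\gamma^p=\id$, and let the width of
$K$ be at most $\delta/p$. Suppose that
\begin{enumerate}
\item no element of order $p$ in $\Pi$ moves a point of $N$ by a
distance $\le\delta$;
\item $f_*[X]\ne0$ in $H_n(R_{\delta+2D}/\Pi;k)$.
\end{enumerate}
Then $\gamma=\id$.
\end{proposition}

\begin{proof}
Let $C$ act on $Y=N^p/\Pi$ by cyclic permutation, and consider the
equivariant sheaf
\begin{equation}\label{eq:2.1}
\cK=K(x_0,x_1)\otimes K(x_1,x_2)\otimes\cdots\otimes K(x_{p-1},x_0).
\end{equation}
It has the equivariant section $s^{\otimes p}$. It is supported in the
compact set $Z$ where $d(x_i,x_j)\le\delta$ for all $i,j$. A fixed
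point of $C$ in $Z$ satisfies $x_{i+1}=\alpha x_i$ for some
$\alpha\in\Pi$ with $\alpha^p=1$. By (1) the fixed set in $Z$ is
therefore the diagonal $X$, and $\cK|_X=L^{\otimes p}$.

Integrating over $x_1,\dots,x_{p-1}$ and using Lemma~\ref{lem:2.2} we
get
\begin{equation}\label{eq:2.2}
\Gamma(Y;\cK)=\Gamma(X;K^{\circ p}|_\Delta)\cong\Gamma(X;k),
\end{equation}
with $s^{\otimes p}$ corresponding to $1$. By Lemma~\ref{lem:2.1}(1),
integration over $X$ defines an equivariant morphism
$\tr:\Gamma(Y;\cK)\to k[-n]$.

By (2) there is a class $b\in H^n(R_{\delta+2D}/\Pi;k)$ with
$f^*b=c$. The map
\[
\beta:Z\to R_{\delta+2D}/\Pi,\qquad
\beta(x_0,\dots,x_{p-1})=\frac1p\sum f(x_i),
\]
is invariant under $C$, so $\beta^*b$ is an equivariant class. Let
$w=\beta^*b\cdot s^{\otimes p}$. Since $\beta$ is linearly homotopic
to $f(x_0)$, the ordinary class underlying $w$ corresponds under
(\ref{eq:2.2}) to $c$. Hence $\tr(w)\ne0$ and $w$ is not torsion. By
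Lemma~\ref{lem:2.1}(2) neither is $w|_X=c\,P(s)$. Therefore
\[
P(cs)=\pm ec\,P(s)\ne0 .
\]
So $cs\ne0$, and Lemma~\ref{lem:2.3} applies.
\end{proof}

\begin{remark}\label{rem:2.5}
The complex $R_\infty$ is contractible and $\Pi$ acts on it with
finite stabilizers. So $R_\infty/\Pi$ has the rational homology of
$\Pi$, and also its mod $p$ homology if $\Pi$ has no element of order
$p$. In the latter case (1) and (2) hold for every $\delta$, provided
that the image of $[X]$ in $H_n(\Pi;k)$ is non-zero.
\end{remark}

\section{Canonical circle actions}\label{sec:3}

We recall the theorem of \cite[Proposition 3.2 and Theorem 3.7]{GKS}.
Let $\tau_\theta$ be an isotopy of canonical transformations of
$T^*_0N$ with $\tau_0=\id$. There is a unique sheaf on
$N\times N\times\RR$ which restricts to $k_\Delta$ at $\theta=0$ and
whose microsupport, off the zero section, is the Lagrangian swept out
by the graphs of the $\tau_\theta$. Its restrictions $K_\theta$ act on
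sheaves by equivalences which transport microsupports by $\tau_\theta$
and fix locally constant sheaves. More generally, a sheaf with
microsupport in one member of a smooth family of compact Legendrians,
over a contractible base, extends uniquely to the family. We refer to
all of this as \emph{transport}.

\begin{proof}[Proof of Theorem~\ref{th:1}]
Dividing the circle by a finite subgroup changes $A$ by a finite
index, and does not change the rational homology of $\Pi=\pi_1(X)/A$.
So we may assume that the action is effective. Suppose that the image
of $[X]$ in $H_n(\Pi;\QQ)$ is non-zero. Then $\Pi$ is infinite. Let
$N$ be the corresponding cover. By the definition of $A$ the action
lifts to an action $\tau_\theta$, $\theta\in\RR/\ZZ$, on $T^*_0N$
which commutes with $\Pi$.

Let $\delta$ be an upper bound for the speed of the projections of the
orbits to $N$. By uniqueness the sheaves $K_\theta$ descend to $M$.
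For $\theta\ge0$ the family is locally constant on the set
$d(x,y)>\delta\theta$, and vanishes there when $\theta=0$. So
$K_\theta$ has width at most $\delta\theta$. It quantizes
$\tau_\theta$.

Now take $\gamma=\tau_{1/p}$ and $K=K_{1/p}$, and note that $\delta$
does not depend on $p$. The elements of $\Pi$ which move some point by
at most $\delta$ form finitely many conjugacy classes. So condition
(1) of Proposition~\ref{prop:2.4} holds for large $p$. The space
$R_{\delta+2D}/\Pi$ is a compact polyhedron, and by
Remark~\ref{rem:2.5} the class $f_*[X]$ has infinite order in its
integral homology. So condition (2) also holds for large $p$. Hence
$\tau_{1/p}=\id$, which contradicts effectiveness.

Since $A$ is amenable, Gromov's mapping theorem \cite[\S3.1]{Gr} says
that the simplicial volume of $X$ is the $\ell^1$-seminorm of the
image of $[X]$ in $H_n(\Pi;\RR)$. This gives the last assertion.
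\end{proof}

\section{Periodic Hamiltonian diffeomorphisms of $T^*X$}\label{sec:4}

To handle transformations which are not homogeneous we add a variable
$t$, with dual variable $\tau$, as in \cite{Ta,GS}. For a manifold $Z$
let $\cT(Z)$ be the category of sheaves $F$ on $Z\times\RR$ for which
the natural map $F*k_{[0,\infty)}\to F$ is an isomorphism. Here $*$ is
convolution in $t$ with proper supports, so the condition says that
the stalk of $F$ at $(z,t)$ is $\Gamma_c(\{z\}\times(-\infty,t];F)$.
These sheaves have microsupport in $\{\tau\ge0\}$. In this section a
kernel is an object of $\cT(X\times X)$, composition includes
convolution in $t$, and the unit is $\one=k_{\Delta\times[0,\infty)}$.
We put $E=k_{X\times[0,\infty)}$.

We say that $F\in\cT(X\times Z)$ is \emph{bounded by $j$} if
$|\xi|\le j\tau$ on $\ms(F)$, where $\xi$ is the covector on $X$. Let
$P_j$ be the kernel which is zero for $t<0$ and, for $t\ge0$, is the
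kernel of \cite{GKS} for the geodesic flow at time $-t/j$. This is the
microlocal projector of the open disc bundle of radius $j$
\cite{Ch,Zh}. We use the following properties.

\begin{itemize}
\item $P_j$ is symmetric in its two variables, is bounded by $j$, and
has the same microsupport as $\one$ in the region $|\xi|<j\tau$.
\item There are morphisms $P_1\to P_2\to\cdots$ with colimit $\one$.
(When $t/j$ is less than the injectivity radius, $P_j$ is the constant
sheaf on the set $t\ge j\,d(x,y)$.)
\item If $F$ is bounded by $i<j$ then $P_j\circ F\to F$ is an
isomorphism. This is Tamarkin's separation theorem \cite{Ta,GS}, since
the cone of $P_j\to\one$ has microsupport in $|\xi|\ge j\tau$.
\end{itemize}

Let $g$ be as in Theorem~\ref{th:2}. Its isotopy lifts to
$T^*X\times\RR$. The $p$-th power of the lift of $g$ is translation in
$t$ by a constant, and we add a constant to the Hamiltonian so as to
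make this translation zero.

\begin{lemma}\label{lem:4.1}
There is a kernel $K$ whose microsupport in $\{\tau>0\}$ lies in the
graph of the lift of $g$, and such that $K^{\circ p}\cong\one$. Each
kernel $K_j=K\circ P_j$ is bounded in both variables and vanishes for
$t\ll0$. There is a section $s$ of $K_1$ such that the image of
$s^{\circ p}$ in $K^{\circ p}$ is non-zero.
\end{lemma}

\begin{proof}
If $F$ is bounded, cut off the Hamiltonian outside a compact set whose
interior contains the trajectories of the points $(x,\xi/\tau)$ of
$\ms(F)$, and transport $F$ along the resulting isotopy. By uniqueness
of transport the result, $gF$, does not depend on the cutoff. It is
bounded. If $F$ vanishes for $t\ll0$, or for $t\gg0$, so does $gF$.

Put $K=\varinjlim gP_j$. For bounded $F$ we have
$K\circ F=\varinjlim g(P_j\circ F)=gF$. In particular $K_j=gP_j$ and
$K^{\circ p}=\varinjlim g^pP_j$. On any compact subset of $\{\tau>0\}$
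the microsupport of $gP_j$ lies in the graph once $j$ is large, and so
the same is true of the colimit. Likewise the microsupport of
$K^{\circ p}$ in $\{\tau>0\}$ lies over $\Delta\times\{0\}$. So
$K^{\circ p}$ is locally constant in $t$ off this set. The formula for
stalks in $\cT$ then shows that
$K^{\circ p}=V\boxtimes k_{[0,\infty)}$ for a sheaf $V$ on $\Delta$.
Since $K^{\circ p}\circ E=g^pE$ is the constant sheaf for $t\gg0$, we
get $V\cong k_X$.

The sections of $K_1$ are those of $K_1\circ E=gE$. This sheaf is
constant for $t\gg0$ and has microsupport in $\{\tau\ge0\}$, so the
section $1$ extends from $t\gg0$ to a global section $s$. We can
regard $s$ as a morphism from a translate of $E$ to $gE$ whose cone
vanishes for $t\gg0$. The functor $g$ preserves this property. Hence
the morphism induced by $s^{\circ p}$ is an isomorphism for $t\gg0$.
\end{proof}

Let $L$ be the restriction of $K$ to $\Delta\times\{0\}$.
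Lemma~\ref{lem:2.3} carries over as follows.

\begin{lemma}\label{lem:4.2}
The class $cs\in H^n(X;L)$ is zero.
\end{lemma}

\begin{proof}
Otherwise duality gives a morphism $K\to k_{\Delta\times\{0\}}$ which
sends $s$ to $1$. Convolving with $k_{[0,\infty)}$ we lift it to
$\eta:K\to\one$. A section of $\one$ is determined by its value at
$t=0$, so $\eta(s)=1$. Then $\eta^{\circ p}$ is a non-zero
endomorphism of $\one$, hence invertible, and $\one$ is a direct
summand of $K$. This forces $g=\id$.
\end{proof}

In \S\ref{sec:2} we obtained an equivariant extension of $c$ from the
fundamental group. Here we will use instead the action of $g$ on
$T^*X$, and for this we have to microlocalize. In
$(X\times X\times\RR)^p$, with coordinates $(x_i,y_i,t_i)$, let
\[
Y'=\{y_i=x_{i+1}\text{ for all }i\},\qquad
Y=Y'\cap\{t_0+\dots+t_{p-1}=0\}.
\]
The codimension of $Y$ is $d=np+1$. Let $\cF=K^{\boxtimes p}$ and
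$\cK=\cF|_Y$. The fixed set of $C$ in $Y$ is $X$, and
$\cK|_X=L^{\otimes p}$. As in (\ref{eq:2.2}),
\begin{equation}\label{eq:4.1}
\Gamma_c(Y;\cK)=\Gamma(X;K^{\circ p}|_{\Delta\times\{0\}})
\cong\Gamma(X;k),
\end{equation}
and we have an equivariant morphism $\tr:\Gamma_c(Y;\cK)\to k[-n]$.
Since $K_1$ vanishes for $t\ll0$, the section $s^{\otimes p}$ has
compact support in $Y$. By Lemma~\ref{lem:4.1} we may take it to
correspond to $1$ in (\ref{eq:4.1}).

On the conormal bundle of $Y$ all the $\tau_i$ have a common value
$\tau$. Let $\Omega$ be the open subset $\{\tau>0\}$ of this bundle,
and let $\mu_Y\cF$ be Sato's microlocalization. Its direct image to
$Y$ with proper supports is $\cK[-d]$, and its restriction to the zero
section is $\Gamma_Y\cF|_Y$ \cite[Theorem 4.3.2]{KS}.

\begin{lemma}\label{lem:4.3}
The morphism $\Gamma_c(\Omega;\mu_Y\cF)\to\Gamma_c(Y;\cK)[-d]$ has a
$C$-equivariant right inverse.
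\end{lemma}

\begin{proof}
Let $\cF_j=K_j^{\boxtimes p}$. Since $K_j$ is bounded in both
variables, $\mu_Y\cF_j$ is supported on the union of $\Omega$ and the
zero section. So there are equivariant triangles
\begin{equation}\label{eq:4.2}
\Gamma_c(\Omega;\mu_Y\cF_j)\to\Gamma_c(Y;\cF_j)[-d]\to
\Gamma_c(Y;\Gamma_Y\cF_j).
\end{equation}
The colimit of the middle terms is $\Gamma_c(Y;\cK)[-d]$, and the map
to it from the colimit of the first terms factors through
$\Gamma_c(\Omega;\mu_Y\cF)$. It is therefore enough to show that the
colimit of the third terms is zero. For this we may forget the action
of $C$.

The submanifold $Y'$ is non-characteristic for $\cF_j$, again by
boundedness, and $\sum t_i$ is proper on the support of $\cF_j$. So
the third term in (\ref{eq:4.2}) is, up to a fixed shift, the costalk
at $0$ of the sheaf on $\RR$ obtained by integrating $K_j^{\circ p}$
over $\Delta$. Now $K_j^{\circ p}$ ends with the factor $P_j$, so
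$K_j^{\circ p}\circ P_{j+1}\cong K_j^{\circ p}$. On the other hand,
for $i$ large,
\[
K_i^{\circ p}\circ P_{j+1}\cong K^{\circ p}\circ P_{j+1}\cong P_{j+1}.
\]
Hence $K_j^{\circ p}\to K_i^{\circ p}$ factors through $P_{j+1}$. The
integral of $P_{j+1}$ over $\Delta$ is supported in $[0,\infty)$ and
has microsupport in $\{\tau\ge0\}$, so its costalk at $0$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
At a point of $\Omega\cap\ms(\cF)$ the points $(x_i,\xi_i/\tau)$ run
through an orbit of $g$. So $(x_0,\xi_0/\tau)$ defines an equivariant
map from the support of $\mu_Y\cF|_\Omega$ to $T^*X$, where $C$ acts
on $T^*X$ as the group generated by $g$. This makes
$\Gamma_c(\Omega;\mu_Y\cF)$ an equivariant module over
$\Gamma(T^*X;k)$. Use Lemma~\ref{lem:4.3} to lift $s^{\otimes p}$ to
an equivariant class $\zeta$ in this module, and define an equivariant
morphism
\[
\lambda:\Gamma(T^*X;k)\to k[-n],\qquad \lambda(a)=\tr(a\zeta).
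\]
By (\ref{eq:4.1}), $\lambda(c)\ne0$.

Let $\nu\in H^{np}_C(T^*X;k)$ be the pullback of the external power
$c^{\boxtimes p}\in H^{np}_C(X^p;k)$ by the map which sends a point to
the projection of its orbit. Then
$\lambda(\nu)=\tr(c^{\boxtimes p}s^{\otimes p})$. The restriction of
$c^{\boxtimes p}s^{\otimes p}$ to $X$ is $\pm P(cs)$, which is zero by
Lemma~\ref{lem:4.2}. So this class is torsion, and
\begin{equation}\label{eq:4.3}
\lambda(\nu)=0 .
\end{equation}

Suppose now that $z$ is an $n$-cycle in $\Fix g$ with $c(z)\ne0$.
Evaluation on $z$ is an equivariant morphism
$\Gamma(T^*X;k)\to k[-n]$, and by Lemma~\ref{lem:2.1}(1) it is a
non-zero multiple of $\lambda$. But $\nu$ restricts on $\Fix g$ to the
pullback of $P(c)=ec$, whose value on $z$ is not zero. This
contradicts (\ref{eq:4.3}) and proves the first assertion.

Consider next a symplectic circle action, which we may assume to be
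effective. It is Hamiltonian, as one sees by averaging the canonical
one-form. Let $F$ be its fixed set. By what we have proved, the image
of $H_n(F;\ZZ)$ in $H_n(T^*X;\ZZ)=\ZZ$ is divisible by every prime, so
it is zero.

Finally, the Borel construction of the action has fundamental group
$\Pi=\pi_1(X)/A$. So a class $b\in H^n(\Pi;\QQ)$ defines an
$S^1$-equivariant class on $T^*X$, whose restriction to
$F\times BS^1$ is $b|_F\otimes1$. If $b[X]\ne0$, this class is not
killed by any power of the generator of $H^2(BS^1;\QQ)$, because the
projection of the Serre spectral sequence onto its top row is linear
over $H^*(BS^1;\QQ)$. By Borel localization $b|_F\ne0$, and we have
just excluded this.
\end{proof}

\section{Sheaves along a Legendrian sphere}\label{sec:5}

In this section and the next $n\ge4$, $N$ is the universal cover of
$X$, and $\gamma$ is any canonical transformation of $T^*_0N$ which
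commutes with $\Pi=\pi_1(X)$. A kernel for $\gamma$ is a family of
sheaves on $N$ with microsupports along the Legendrian spheres
\[
\Lambda_x=\gamma(S^*_xN),\qquad x\in N .
\]
Here we construct such sheaves without regard to their supports. We
start from Guillermou's doubling construction \cite{Gui}, which he
applied to Legendrians without Reeb chords. Our spheres have chords,
but only in high degrees. That high degrees leave no room for
obstructions is a familiar principle in symplectic field theory; see
for example \cite{La}.

Let $h$ be the function $|\xi|\circ\gamma^{-1}$. We write $T_s$ for
its Hamiltonian flow and also for transport along this flow. Since
$h>0$ there are continuation morphisms $T_sF\to T_{s'}F$ for
$s\le s'$ \cite{GKS}. A \emph{chord} is a point of
$T_s\Lambda_x\cap\Lambda_{x'}$ with $s>0$. Chords correspond to
geodesics from $x$ to $x'$. We only use pairs $x,x'$ which are not
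conjugate along any geodesic. For given $x$ this holds for almost all
$x'$, and it holds for $x'=x$ if the metric is generic.

Since $\Lambda_x$ is $2$-connected it carries a simple microlocal
sheaf, unique up to shift \cite[Part 10]{Gui}. Since $N$ is simply
connected we can choose these shifts continuously in $x$. Consider a
chord of length $s_0$. After a contact isotopy we may assume that the
following holds over a small box $U$ about its projection, with
coordinates $(z,t)$. The Legendrians $\Lambda_{x'}$ and
$T_s\Lambda_x$ each have a single sheet, and their microlocal sheaves
are represented by
\begin{equation}\label{eq:5.1}
k_{\{t\ge0\}}[a]\quad\text{and}\quad k_{\{t\ge f_s(z)\}}[b],
\qquad f_s(z)=Q(z)+s-s_0 .
\end{equation}
Here $Q$ is a non-degenerate quadratic form. If it has $m$ positive
squares we define the \emph{degree} of the chord to be $m-a+b$.

\begin{lemma}\label{lem:5.1}
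Every chord has degree at least $n-1$.
\end{lemma}

\begin{proof}
By \cite[\S7.5]{KS} the shift of a simple sheaf is a grading of its
Legendrian, that is, a lift of its tangent planes to the infinite
cyclic Maslov cover of the Lagrangian Grassmannian bundle. It varies
continuously under transport, and $m-a+b$ is the Maslov index of the
intersection of the two graded Legendrians. Since $S^*N$ is simply
connected, $d\gamma$ lifts to the Maslov cover. So the degree is the
same as for $\gamma=\id$.

In that case the sheaves are $k_x$ and $k_{x'}$. For small $s$,
$T_sk_x$ is the constant sheaf on an open ball, shifted by $n$, and a
short geodesic has degree $n-1$. Each conjugate point raises the
Maslov index by its multiplicity. The degree is thus $n-1$ plus the
Morse index of the geodesic.
\end{proof}

\begin{proposition}\label{prop:5.2}
There is a bounded complex $F$ on $N$ with $\ms^\infty(F)=\Lambda_x$
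which is simple along $\Lambda_x$.
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda_x$. For small $s>0$ the doubling construction
\cite[Part 11]{Gui}, \cite{KL} gives a sheaf $D_s$ on $N$ which is
simple along $\Lambda\cup T_s\Lambda$. Locally it is the fiber of
$G\to T_sG$, where $G$ represents the microlocal sheaf on $\Lambda$.
We claim that the family $D_s$ extends to all $s>0$. As long as
$T_s\Lambda$ is disjoint from $\Lambda$ it extends by transport, so we
need only pass a chord. By isotopy extension and transport we may
assume that, near $s=s_0$, the Legendrian moves only over a compact
subset of the box $U$, as in (\ref{eq:5.1}).

Take $s$ slightly less than $s_0$. On $U$ the sheaf $D_s$ maps to the
constant sheaf whose stalk is the stalk of $D_s$ below both sheets.
Let $D'$ be the fiber of this map and $V$ its stalk above both sheets.
Over $\{f_s<0\}$ the stalk of $D'$ between the sheets is $k[b-1]$, and
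over $\{f_s>0\}$ it is $k[a]$. There are maps from $V$ to these
stalks, and along $\{f_s=0\}$ they identify $V$ with their direct sum.
The set $\{f_s\le0\}$ is contractible, and $\{f_s\ge0\}$ retracts onto
$\{f_s=0\}\simeq S^{m-1}$. So $D'$ is determined by a triangle
$k[a]\to V\to k[b-1]$ together with a family of splittings
parametrized by $S^{m-1}$. These data are classified by
\[
\widetilde H^{a-b+1}(S^{m-1};k),
\]
where $S^{-1}$ is empty. This group vanishes unless $m-a+b=2$, which
Lemma~\ref{lem:5.1} excludes. Hence $D_s|_U$ is the cone of a map from
a constant sheaf to
\[
k_{\{t\ge0\}}[a]\oplus k_{\{t\ge f_s\}}[b-1].
\]
The space of such maps does not depend on $s$, so the same cone
defines $D_s$ past $s_0$. This proves the claim.

Let $\sigma$ be the variable dual to $s$. The microsupport of the
family consists of $\Lambda$, with $\sigma=0$, and of $T_s\Lambda$,
with $\sigma=-h$. So there are continuation maps, and we put
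$F=\varinjlim D_s$. Fix a small $s_1$. The family
$\cone(D_{s_1}\to D_s)$, $s\ge s_1$, has no microsupport along
$\Lambda$ with $\sigma=0$. In the estimate for a non-proper direct
image along $\RR$ \cite[Theorem 1.16]{GS} only sequences with
$\sigma\to0$ contribute, and $h$ is bounded below by a multiple of
$|\xi|$. Hence $\ms^\infty$ of the cone of $D_{s_1}\to F$ is contained
in $T_{s_1}\Lambda$. It follows that $F$ is simple along $\Lambda$
and, on varying $s_1$, that $\ms^\infty(F)=\Lambda$.

After an isotopy $\Lambda$ is real analytic. Then $F$ is weakly
constructible \cite[\S8.4]{KS}, and since it is simple and $\Lambda$
is compact, the cones of its generization maps are finite dimensional
and lie in a bounded range of degrees. Outside such a range its
cohomology sheaves are locally constant. Truncation therefore makes
$F$ bounded without changing it microlocally.
\end{proof}

The inclusion of locally constant sheaves into all sheaves on $N$ has
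a left adjoint $\ell$ and a right adjoint $r$. Put
\[
F_!=\fib(F\to\ell F),\qquad F_*=\cone(rF\to F).
\]
Then $\Hom(F_!,E)=0=\Hom(E,F_*)$ for every locally constant $E$. The
sheaves $F_!$ and $F_*$ depend only on the image of $F$ in the
quotient $\cQ$ of all sheaves by the locally constant ones, and
\[
\Hom_\cQ(F,G)=\Hom(F_!,G)=\Hom(F_!,G_*)=\Hom(F,G_*).
\]
In particular there is a triangle
\begin{equation}\label{eq:5.2}
\Hom(\ell F,rG)\to\Hom(F,G)\to\Hom_\cQ(F,G).
\end{equation}
As the inclusion is exact, $\ell$ preserves upper bounds on degrees
and $r$ preserves lower bounds. Moreover $\ell F=\varinjlim T_sF$
(cf.\ \cite{Ku}). Indeed the colimit is locally constant by the
estimate used above, and $F\to T_sF$ induces an isomorphism on
morphisms to any locally constant sheaf.

\begin{proposition}\label{prop:5.3}
Let $F$ and $G$ be simple sheaves, with the shifts chosen above, whose
microsupports at infinity are $\Lambda_x$ and $\Lambda_{x'}$. Then the
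fiber of
\begin{equation}\label{eq:5.3}
\Hom_\cQ(F,G)\to\Gamma(S^*N;\mu hom(F,G))
\end{equation}
lies in degrees $\ge n-1$. The target is zero if $x\ne x'$, and is
$\Gamma(\Lambda_x;k)$ if $x=x'$.
\end{proposition}

\begin{proof}
The source is the limit, as $s\to\infty$, of
\[
H_s=\Hom(\fib(F\to T_sF),G).
\]
The sheaves $\fib(F\to T_sF)$ have compact support. For small $s$,
$H_s$ is the target of (\ref{eq:5.3}); this is the Sato--Sabloff
triangle of \cite{KL}. By the microlocal Morse lemma \cite[\S5.4]{KS},
$H_s$ changes only at a chord, and the change can be computed in the
model (\ref{eq:5.1}). There
\[
\Hom(k_{\{t\ge f_s\}},k_{\{t\ge0\}})
\]
is the cohomology of a ball relative to $\{f_s>0\}$, which is $k[-m]$
for $s<s_0$ and zero for $s>s_0$. So each chord contributes to the
fiber of the transition map one copy of $k$, placed in the degree of
the chord. Now apply Lemma~\ref{lem:5.1}, and recall that limits
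preserve lower bounds on degrees.
\end{proof}

\section{The kernel of an arbitrary canonical transformation}
\label{sec:6}

We now assume that $\Pi$ is not virtually cyclic, so that $N$ has one
end or infinitely many. Call a sheaf $K$ on $N$ \emph{normalized} at
$x$ if it has compact support, is simple along
$\ms^\infty(K)=\Lambda_x$, and if
\[
\ell K\text{ lies in degrees }\le-n,\qquad
rK\text{ lies in degrees }\ge0 .
\]
For $\gamma=\id$ the sheaf $k_x$ is an example. Outside the support of
any $K$ we have
\begin{equation}\label{eq:6.1}
\ell K\cong K_![1],\qquad rK\cong K_*[-1].
\end{equation}

\begin{lemma}\label{lem:6.1}
Let $F$ be as in Proposition~\ref{prop:5.2}. There is an integer $a$
such that, outside a compact set, $F_!$ lies in degrees $\le a$ and
$F_*$ lies in degrees $\ge a+n-2$.
\end{lemma}

\begin{proof}
The sheaf $F_!$ is bounded above and $F_*$ is bounded below. So it
suffices to show that if $y$ and $y'$ are far from $x$, then the
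lowest degree of $(F_*)_{y'}$ exceeds the highest degree of $(F_!)_y$
by at least $n-2$.

The \emph{tube} of a proper ray $x_t$, $t\ge0$, is the union of the
projections of the $\Lambda_{x_t}$ to $N$. It is closed and, since
$\gamma$ commutes with $\Pi$, lies within a fixed distance of the ray.
If $y$ is far from $x$ then $x$ lies in an unbounded component of the
complement of a ball of that fixed radius about $y$. So there is a ray
from $x$ whose tube misses $y$, and likewise one whose tube misses
$y'$. We can choose them so that the tubes of their tails are
disjoint. If $N$ has one end, let the tails follow the two halves of a
geodesic line. If it has infinitely many, no end is isolated, and we
let the rays go to different ends.

Transport $F$ along the two rays, obtaining $F_t$ and $F'_t$. On any
compact set $(F_t)_!$ is eventually locally constant and independent
of $t$, so it has a locally constant limit $E$, with $E_y=(F_!)_y$. In
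the same way $(F'_t)_*$ has a limit $E'$ with $E'_{y'}=(F_*)_{y'}$.
Now replace the rays by their tails, with non-conjugate initial
points, so that the tubes are disjoint. We claim that
\begin{equation}\label{eq:6.2}
\Hom(E,E')\cong\Hom_\cQ(F_0,F'_0)[1].
\end{equation}

Let $B$ and $B_c$ be the direct images of the family $(F_t)_!$ along
$[0,\infty)$, without and with proper supports. There are triangles
\[
B_c\to B\to E,\qquad B_0\to B\to(F_0)_! ,
\]
the second of which defines $B_0$. Both $B_c$ and $B_0$ are supported
in the first tube, and near this tube $G=(F'_0)_*$ is isomorphic to
$E'$. The functor $\ell$ is given by a kernel, so it commutes with
direct images with proper supports, and $\ell B_c=0$. Hence
$\Hom(B_c,G)=\Hom(B_c,E')=0$. Since $\Hom(E,G)=0$ we get
$\Hom(B,G)=0$. Therefore
\[
\Hom(E,E')=\Hom(B,E')=\Hom(B_0,E')=\Hom(B_0,G)=\Hom((F_0)_!,G)[1],
\]
which is (\ref{eq:6.2}).

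By Proposition~\ref{prop:5.3}, $\Hom(E,E')$ lies in degrees
$\ge n-2$. If $i$ is the highest degree of $E$ and $i'$ the lowest
degree of $E'$, then its cohomology in degree $i'-i$ is the space of
maps from $H^i(E)$ to $H^{i'}(E')$. This is non-zero, because $N$ is
simply connected and these sheaves are constant. So $i'-i\ge n-2$.
\end{proof}

\begin{proposition}\label{prop:6.2}
For each $x$ there is a normalized sheaf $K$, unique up to
isomorphism. It satisfies $\Gamma(N;K)\cong k$, and its only
endomorphisms in degrees $\le0$ are the scalars.
\end{proposition}

\begin{proof}
By transport it is enough to treat one $x$. Take $F$ and $a$ as in
Lemma~\ref{lem:6.1}. The cone $R$ of $F_!\to F_*$ is locally constant.
Let $R'\to R$ be its truncation to degrees $\le a-1$. By the lemma the
composite $R'\to R\to F_![1]$ is an isomorphism outside a compact set.
Its fiber $K$ therefore has compact support, and is isomorphic to $F$
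in $\cQ$. By (\ref{eq:6.1}), $\ell K$ lies in degrees $\le a-1$ and
$rK$ in degrees $\ge a+n-1$. So a shift of $K$ is normalized.

Let $K$ be any normalized sheaf. Then
\[
\Gamma(N;rK)=\Gamma(N;K)=\Gamma_c(N;K)=\Gamma_c(N;\ell K).
\]
The left side lies in degrees $\ge0$ and the right side in degrees
$\le0$. So $\Gamma(N;K)$ is concentrated in degree zero. After an
isotopy making $\Lambda_x$ analytic, $K$ is constructible, since it is
simple and has compact support. Its characteristic cycle is a cycle in
the disc bundle of $T^*N$ relative to $S^*N$, with boundary
$\pm[\Lambda_x]$. By Kashiwara's index theorem \cite[\S9.5]{KS} and
the Thom isomorphism,
\[
[\Lambda_x]=\pm\chi(N;K)\,[S^*_xN]\quad\text{in }H_{n-1}(S^*N;\ZZ).
\]
As $N$ is not compact its Euler class vanishes, so $[S^*_xN]$
generates an infinite cyclic direct summand. So does its image
$[\Lambda_x]$ under $\gamma$. Hence $\chi(N;K)=1$ and
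$\Gamma(N;K)\cong k$.

Let $K'$ be another normalized sheaf. By Proposition~\ref{prop:5.3},
$K'\cong K[j]$ in $\cQ$ for some $j$. By (\ref{eq:6.1}), $K[j]$ is
then normalized, and the previous paragraph gives $j=0$. The first
term of (\ref{eq:5.2}), for any two of $K$ and $K'$, lies in degrees
$\ge n$. So in degrees $\le0$ morphisms between these sheaves are the
same as in $\cQ$, and the remaining assertions follow from
Proposition~\ref{prop:5.3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
A virtually cyclic group acts properly on a point or a line. If it has
no element of order $p$, its mod $p$ homology therefore vanishes above
degree one. So $\Pi$ is not virtually cyclic.

By Proposition~\ref{prop:6.2} the space of pairs consisting of a
normalized sheaf $K_x$ and an isomorphism $k\to\Gamma(N;K_x)$ is
contractible. Transport gives families of such pairs over contractible
open subsets of $N$. By contractibility these glue to a sheaf on
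$N\times N$, which is equivariant for $\Pi$. Its support is proper
over the first factor, so it descends to a kernel, and this kernel
quantizes $\gamma$. Now apply Proposition~\ref{prop:2.4} and
Remark~\ref{rem:2.5}.
\end{proof}

\section{Application: cones which cannot be cut}\label{sec:7}

We first deduce the theorems of Conner--Raymond and Borel. Here $X$
need not be orientable, since Theorems~\ref{th:1}--\ref{th:3} can be
applied to its orientation cover.

\begin{theorem}\label{th:7.1}
Let $X$ be aspherical, and let $G$ be a compact Lie group acting
effectively on $T^*_0X$ by canonical transformations, with identity
component $G_0$.
\begin{enumerate}
\item $G_0$ is a torus, $\pi_1(G_0)$ injects into the center of
$\pi_1(X)$, and $G_0$ acts with finite stabilizers.
\item If $X=\bbT^n$ then $G_0$ acts freely.
\item If $n\ge4$ and $\pi_1(X)$ has trivial center, then $G$ is finite
and $G\to\Out\pi_1(X)$ is injective.
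\end{enumerate}
Part (1) also holds for effective symplectic actions on $T^*X$.
\end{theorem}

\begin{proof}
Let $T$ be a maximal torus. A non-zero element in the kernel of
$\pi_1(T)\to\pi_1(X)$ would be a non-trivial circle action with $A$
trivial. This contradicts Theorem~\ref{th:1}, or Theorem~\ref{th:2} in
the symplectic case. So this map is injective. It factors through
$\pi_1(G_0)$, and hence $G_0=T$. A circle with a fixed point has $A$
trivial, so the stabilizers are finite. This proves (1).

For (2), suppose that $g\in G_0$ has prime order $p$ and a fixed
point. Lift it to a transformation $\gamma$ of $T^*_0\RR^n$ which has
a fixed point. Then $\gamma^p$ is a deck transformation with a fixed
point, so $\gamma^p=\id$. Moreover $\gamma$ is the end of a lifted
isotopy followed by a deck transformation. Since $\ZZ^n$ is abelian,
both factors commute with it and are quantized by kernels.
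Proposition~\ref{prop:2.4} gives $\gamma=\id$, a contradiction.

For (3), an element of prime order $p$ in the kernel of
$G\to\Out\pi_1(X)$ has a lift $\gamma$ which commutes with $\pi_1(X)$.
Then $\gamma^p$ is a central deck transformation, hence trivial, and
Theorem~\ref{th:3} gives a contradiction. The kernel is thus a compact
Lie group without torsion, so it is trivial. It contains $G_0$, so $G$
is finite.
\end{proof}

Guillemin and Lerman obtain toric cones by cutting $T^*_0\bbT^n$ along
circles of translations. Part (2) shows that the freeness which their
construction requires is automatic for every effective canonical
circle action on this cone.

If $X$ is hyperbolic and $n\ge4$, then $\Out\pi_1(X)$ is the isometry
group of $X$ by Mostow rigidity. So every compact Lie group of
canonical transformations of $T^*_0X$ is isomorphic to a group of
isometries. By \cite{BL} there are closed hyperbolic manifolds of
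every such dimension with trivial isometry group. For these, the
identity is the only canonical transformation of finite order.

Theorem~\ref{th:1} also has a consequence for the operators whose
spectral projectors are studied in \cite{GL}.

\begin{theorem}\label{th:7.2}
Suppose that $X$ has non-zero simplicial volume. If a self-adjoint
classical scalar pseudodifferential operator of order one on $X$ has
its spectrum in $\ZZ$, then its symbol of order one vanishes
identically.
\end{theorem}

\begin{proof}
If $Q$ is such an operator then $e^{2\pi iQ}=I$. By Egorov's theorem
the Hamiltonian flow of its symbol is $2\pi$-periodic, and by
Theorem~\ref{th:1} this flow is trivial. So the symbol is constant,
and being homogeneous of degree one it is zero.
\end{proof}

Finally, Theorem~\ref{th:2} gives obstructions for simply connected
manifolds. Call a graded algebra $H$ \emph{rigid} if every graded
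commutative $\QQ[u]$-algebra which is free over $\QQ[u]$, with
$\deg u=2$, and which reduces to $H$ modulo $u$, is isomorphic to
$H[u]$. Puppe \cite{Pu} has shown that there are simply connected
six-manifolds whose rational cohomology is rigid and generated in
degree two, and has used this to exclude circle actions on them.

\begin{theorem}\label{th:7.3}
If $X$ is oriented and $H^*(X;\QQ)$ is rigid and generated in degree
two, then every symplectic circle action on $T^*X$ is trivial.
\end{theorem}

\begin{proof}
Since $X$ has no odd cohomology, $H^*_{S^1}(T^*X;\QQ)$ is free over
$\QQ[u]$ and reduces to $H^*(X;\QQ)$. By rigidity it contains
nilpotent classes $a_1,\dots,a_{n/2}$ of degree two whose product
reduces to a generator $c$ of $H^n(X;\QQ)$. Let $F$ be the fixed set.
Being nilpotent, the restrictions of the $a_i$ to $F\times BS^1$ have
no term in $u$. So their product restricts to $c|_F\otimes1$. By Borel
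localization this is non-zero, and by Theorem~\ref{th:2} the action is
trivial.
\end{proof}

\begin{remark}
Our arguments use only cohomology, and do not reach the obstructions
which depend on the smooth structure. In particular we do not know
whether the theorem of Atiyah and Hirzebruch on the $\hat A$-genus of
a spin manifold holds for canonical circle actions.
\end{remark}

\end{document}
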